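\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}

\title[Isomorphic groups and different homotopy types]{Line arrangements with isomorphic fundamental groups and different homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fundamental group of the complement of a line arrangement does not determine its homotopy type, even when the combinatorics is fixed. We construct two real arrangements, Galois-conjugate over $\mathbb Q(\sqrt2)$, whose complements in the complex projective plane have isomorphic fundamental groups and are not homotopy equivalent. We also show that one combinatorics and one group can carry arbitrarily many homotopy types. In particular, Libgober's question of 1986 on the homotopy type of plane curve complements has a negative answer already for unions of lines.
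\end{abstract}

\maketitle

\section*{Introduction}

A line arrangement in $\PP^2=\PP^2(\C)$ has three basic topological invariants, each of which determines the next: its embedded type, the homotopy type of its complement, and the fundamental group of its complement. None of them is combinatorial, by Rybnikov's theorem~\cite{Ryb}. Artal, Cogolludo, Guerville-Ball\'e and Marco~\cite{ACGM} showed that the group can change even under Galois conjugation, and Artal, Guerville-Ball\'e and Viu-Sos~\cite{AGV} found real arrangements with equal combinatorics and distinct groups.

It is natural to ask whether the three invariants are really different. The first two are. Falk~\cite{Falk} gave homotopy equivalent complements with different combinatorics, and Guerville-Ball\'e~\cite{GB} gave Zariski pairs with homotopy equivalent complements. The comparison of the last two goes back to Libgober~\cite{Lib}, who asked whether the complement of an affine plane curve is determined up to homotopy by its fundamental group and its Euler characteristic. The answer is positive for arrangements whose group is a product of free groups (Williams~\cite{Wil}) and for curves whose group is free (Cogolludo and Elduque~\cite{CE}). For abstract finite $2$-complexes it is negative, by the work of Dunwoody~\cite{Dun} and Metzler~\cite{Met}.

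We prove that the answer is negative for line arrangements. Theorem~\ref{thm-pair} gives an arithmetic Zariski pair of real arrangements with isomorphic groups whose complements are not homotopy equivalent. Theorem~\ref{thm-many} gives arbitrarily many homotopy types with the same combinatorics and the same group. The proofs use no machine computation. The arrangements have many lines, and we have not tried to reduce their number.

The idea is as follows. Our groups have the form $K\rtimes Q$ with $Q$ free, and thirteen double points provide generators of the $\Z Q$-module $H_2(K)$. A homotopy equivalence changes these generators by an invertible matrix. We find eight lines whose monodromy is normalized by a braid that changes them by a matrix of impossible determinant. The remaining lines have two purposes. Some make the determinant well defined. The others cut the realization space into pieces related by that braid, and prevent automorphisms of the group from repairing the determinant.

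The obstruction is a variant of Metzler's bias~\cite{Met} and of the determinants used by Lustig~\cite{Lus} to separate Nielsen classes. The control of automorphisms starts from resonance, as in \cite{Mar,ACGM}. Studying a quotient of a pure braid group by forgetting strands is an idea we take from Cohen and Falk~\cite{CF}.

In \S\ref{sec-real} we construct the arrangements. In \S\ref{sec-rigid} we study the automorphisms of their groups, and in \S\ref{sec-groups} we prove that these groups are isomorphic. The determinant and the proofs of the two theorems are in \S\ref{sec-bias}.

\section{Combinatorics and realizations}\label{sec-real}

\subsection{Strands and monodromy}

Fix affine coordinates $(z,w)$. A \emph{strand} is a non-vertical line $w=u(z)$. Two strands \emph{meet at time} $h$ if $u(h)=v(h)$; parallel strands meet at time $\infty$. For a finite set $U$ of strands, let $T(U)\subset\C$ be the set of finite meeting times. We fix a base time and identify $U$ with a finite subset of the fiber over it.

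We write $F(U)$ for the fundamental group of $\C\setminus U$, based near infinity, and $P(U)$ for the pure braid group. The \emph{monodromy group} $G(U)\subset P(U)$ is the image of $\pi_1(\C\setminus T(U))$. Let $\ell_{uv}$ be the linking number of two strands. If they meet at time $h$, then on $G(U)$ it equals the winding number $\omega_h$ around $h$, where $\omega_\infty=0$. The kernel of $P(U\cup e)\to P(U)$ is the group $\pi_1(\C\setminus U,e)\cong F(U)$ of \emph{pushes} of $e$. We refer to \cite{FM} for mapping class groups.

An \emph{arc} is an isotopy class of embedded paths joining two points of $U$ and otherwise missing $U$. The Dehn twist around an arc $\gamma$ is denoted by $T_\gamma$. For a path $\gamma$ from $u$ to $v$, let $n_a(\gamma)\in\Z$ be its winding number around a third point $a$, relative to a fixed reference arc. Then
\begin{equation}\label{eq-wind}
n_a(g\gamma)-n_a(\gamma)=\ell_{va}(g)-\ell_{ua}(g),\qquad g\in P(U).
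\end{equation}

Suppose that some pairs of strands are declared \emph{nodal}, each of them meeting at a finite time at which no other pair meets. Let $V\subset\C$ be a finite set that omits these times and contains the rest of $T(U)$. We consider the arrangement formed by $U$, the vertical lines over $V$, and the line at infinity. Let $M$ be its complement, and put $\pi=\pi_1(M)$ and $Q=\pi_1(\C\setminus V)$.

For each nodal pair $f$, a path from the base time to its meeting time defines an arc $\gamma_f$, which we use as reference arc. The \emph{vanishing arcs} are the elements of the $G(U)$-orbits of the $\gamma_f$. Their twists generate a normal subgroup $R(U)$ of $G(U)$. Let $K$ be the quotient of $F(U)$ by the relations saying that the two meridians joined by a vanishing arc commute. Equivalently, $K$ is the largest quotient of $F(U)$ on which $R(U)$ acts trivially.

\begin{prop}\label{prop-zvk}
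We have $\pi=K\rtimes Q$, where $Q$ acts through a surjection $Q\to G(U)/R(U)$. If $M_K\to M$ is the covering with fundamental group $K$, then $H_2(M_K)$ is a free $\Z Q$-module. It has a basis of tori $\mathbb T_f$, one around each nodal pair, and it surjects onto $H_2(K)$.
\end{prop}

\begin{proof}
This is the method of Zariski and van Kampen in the form given in \cite{Lib}. The space $M_K$ lies over the universal covering of $\C\setminus V$. Up to homotopy it is obtained from one fiber by attaching a $2$-cell along a commutator for each lift of each nodal time. The group $Q$ permutes these lifts freely. The splitting comes from a section near infinity, and the last assertion is Hopf's theorem.
\end{proof}

A \emph{clique} is a set of strands containing no nodal pair. For a clique $C$, the free group $F(C)$ is a $Q$-equivariant quotient of $K$.

\subsection{Adding a strand}

There are two situations in which we can compute the effect of a new strand $e$ on the monodromy group.

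\begin{lem}\label{lem-pencil}
Let $C\subset U$ be the set of all strands through a point lying over a time $h\in T(U)\cup\{\infty\}$. Let $e$ pass through this point and meet the strands of $U\setminus C$ at distinct finite times outside $T(U)$. Then $G(U\cup e)$ consists of the braids whose restriction to $U$ lies in $G(U)$ and whose restriction to $C\cup e$ is the full twist to the power $\omega_h$. In particular, it contains the pushes along the normal closure of the meridians of $U\setminus C$. For a generic strand $e$ the same holds with $C=\emptyset$.
\end{lem}

\begin{proof}
One inclusion is clear, so it suffices to find the pushes. Let $M^\circ\subset\C^2$ be the complement of $U$ and of the vertical lines over $T(U)$. Projection from the given point maps $M^\circ$ onto a punctured line with fundamental group $F(C)$. Its fibers are smooth and irreducible, and $e\cap M^\circ$ is a general fiber. By \cite[Lemma~1.5]{Nori}, the sequence $\pi_1(e\cap M^\circ)\to\pi_1(M^\circ)\to F(C)$ is exact. Thus each element of the kernel of $F(U)\to F(C)$ comes from a loop in $e\cap M^\circ\cong\C\setminus T(U\cup e)$, and the monodromy of this loop is the corresponding push. For generic $e$, use Zariski's theorem on generic lines.
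\end{proof}

\begin{lem}\label{lem-steep}
Let $U$ depend holomorphically on a parameter $\varepsilon$ near $0$, and let $u,v,a,a'\in U$ be distinct. Suppose that $v$ meets $a$ at time $h$ and that $u$ meets $a'$ at time $h+\varepsilon$. Suppose also that for $\varepsilon=0$ the strands remain distinct and no other pair meets at time $h$. Let $e$ meet $u$ at time $h$ and $v$ at time $h+\varepsilon$. For small $\varepsilon\ne0$, the strand $e$ meets the other strands at distinct new times near $h$, and
\[
G(U\cup e)=\{g:\ g|_U\in G(U),\ \ \ell_{eu}(g)=\ell_{va}(g),\ \ \ell_{ev}(g)=\ell_{ua'}(g)\}.
\]
\end{lem}

\begin{proof}
Put $z=h+\varepsilon\zeta$ and let $\zeta$ range over a large fixed disc, the \emph{window}. There the points of $U$ move by $O(\varepsilon)$, while $e=u(h)+\zeta\,(v(h)-u(h))+O(\varepsilon)$. The points $v,a$ form a close pair, whose difference is proportional to $\varepsilon\zeta$, and $e$ crosses this pair near $\zeta=1$. Likewise, $e$ crosses the pair $u,a'$ near $\zeta=0$. This proves the assertion on times.

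Remove a small disc around each of the two pairs, and let $F_0\subset F(U)$ be the subgroup of loops avoiding these discs. Every $\gamma\in F_0$ is traced by $e$ along a loop in the window. The monodromy of that loop is $\gamma\kappa$, where $\kappa$ twists the pairs $v,a$ and $u,a'$ as many times as $\zeta$ winds around $0$ and $1$, respectively. Note that $\kappa$ commutes with $F_0$. Hence $G(U\cup e)$ contains $[F_0,F_0]$, and the $F_0$-conjugates of a meridian of each point outside the two pairs.

The function $(e-v)/(a-v)$ is a M\"obius transformation of $\zeta$. It maps a small disc around $\zeta=1$ onto a large disc containing $0$ and $1$. So $G(U\cup e)$ contains a meridian of $a$ which, together with the boundary loop $\partial\in F_0$, generates the fundamental group of the punctured disc around $v,a$. The twists $\kappa$ conjugate this meridian by powers of $\partial$, and the twist attached to $\partial$ itself fixes it. Therefore all its $F_0$-conjugates lie in $G(U\cup e)$. The same holds for $a'$.

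These meridians generate $F(U)$ together with $F_0$. So their $F_0$-conjugates generate their normal closure $F_1$, and $F(U)=F_1F_0$. Finally, $F_1[F_0,F_0]$ is the group of all pushes with $\ell_{eu}=\ell_{ev}=0$. The lemma follows.
\end{proof}

\begin{lem}\label{lem-arcs}
Let $\gamma,\gamma'$ be arcs for $U\cup e$, with ends in $U$, which agree when $e$ is forgotten.
\begin{enumerate}
\item If $C\subset U$ does not contain both ends, they differ by a push along the normal closure of the meridians of $U\setminus C$.
\item Let $u,v\in U$. If $\{u,v\}$ is not the pair of ends, or if $n_e(\gamma)=n_e(\gamma')$, they differ by a push with $\ell_{eu}=\ell_{ev}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
They differ by some push, which we may multiply by any loop disjoint from $\gamma$. For a suitable basis of meridians, such loops include the meridians of the points other than the ends, and the product of the meridians of the two ends. They generate $F(C)$ in case (1). In case (2) they realize every value of $(\ell_{eu},\ell_{ev})$, unless $u,v$ are the ends. Then they realize the diagonal values, which suffices by~\eqref{eq-wind}.
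\end{proof}

\subsection{The inner strands}

Fix a real number $B>2$ and a large rational number $m$, and put $\theta=m/(m-1)$. Let $U_0$ consist of the eight strands
\begin{align*}
s&=0,& x_1&=1,& x_2&=m(z-1),& x_3&=z-\theta,\\
t&=z,& y_1&=B,& y_2&=m(z-B),& y_3&=z-\theta B.
\end{align*}
We call $\{x_j,y_j\}$ the $j$-th \emph{block}. Two strands in different blocks form a \emph{cross pair}. The parallel classes are $\{s,x_1,y_1\}$, $\{x_2,y_2\}$ and $\{t,x_3,y_3\}$. Apart from the cross pairs, the finite meetings are
\[
\begin{array}{c|ccccc}
\text{time}&0&1&B&\theta&\theta B\\\hline
\text{pairs}&st&tx_1,\ sx_2&ty_1,\ sy_2&tx_2,\ sx_3&ty_2,\ sy_3 .
\end{array}
\]
The first and third blocks meet at the times $1+\theta$, $1+\theta B$, $B+\theta$ and $B+\theta B$. Lemma~\ref{lem-steep} applies to the addition of either $x_2$ or $y_2$ to the six strands outside the second block. So the twelve cross pairs meet at twelve distinct times that are not in the table. \emph{The nodal pairs, now and later, are $\{s,t\}$ and the twelve cross pairs.}

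Let $S=\C\setminus\{1,B\}$ and $\FF=\pi_1(S,0)$. The fiber coordinates $w$, $z-w/m$ and $(z-w)/\theta$ place the first, second and third block, respectively, at the points $1,B$. In these three coordinates the position of $(s,t)$ is
\begin{equation}\label{eq-frames}
(0,z),\qquad (z,z/\theta),\qquad (z/\theta,0).
\end{equation}
We use the path defining $\alpha=\gamma_{\{s,t\}}$ to move the base time near $0$ when reading~\eqref{eq-frames}. A loop of times then gives two elements $g_1,g_2\in\FF$, the classes of the loops traced by $z$ and by $z/\theta$.

Next add two generic strands $b_1,b_2$. Let $b_i$ meet $s$ at time $p_i$ and $t$ at time $p_i'$.

Let $(u,v)$ be a cross pair, with $v$ in the block of higher index. A \emph{bridge} for $(u,v)$ between two non-nodal times $h\neq\infty$ and $h'$ consists of three strands, added in this order:
\begin{itemize}
\item $e_1$ is generic among the strands meeting $u$ at time $h$; it meets $v$ at a new time $k$;
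\item $e_2$ meets $v$ at time $h'$ and $u$ at time $k+\varepsilon$, with $\varepsilon$ small and generic;
\item $e_3$ meets $u$ at time $k$ and $v$ at time $k+\varepsilon$.
\end{itemize}
Lemma~\ref{lem-pencil} applies to $e_1$ and $e_2$, and Lemma~\ref{lem-steep} to $e_3$. By~\eqref{eq-wind}, the monodromy changes $n_{e_1}+n_{e_2}+n_{e_3}$ by $\omega_{h'}-\omega_h$ on arcs from $u$ to $v$.

For each cross pair we add four bridges, with
\[
(h,h')=(p_1,1),\quad (p_1',\infty),\quad (p_2,\infty),\quad (p_2',\theta B).
\]
Let $\delta_1,\dots,\delta_4$ be the corresponding differences $\omega_{h'}-\omega_h$. The resulting set $U_1$ is the set of \emph{inner} strands. Its only strands of slope $0$ are $s,x_1,y_1$.

\subsection{The outer strands}

Let $c$ be a loop in $S$ representing the commutator of a basis of $\FF$. We are going to replace $s$ by the strand $w=\xi$ and move $\xi$ along $c$, keeping the other inner strands fixed. Let $D$ be a disc whose interior contains all finite meeting times of inner strands throughout this motion, and put the base time on $\partial D$. If $D$ is large, some disc in the base fiber contains $c$, $x_1$ and $y_1$, and no inner strand of nonzero slope. The motion therefore defines a push $\beta\in P(U_1)$ supported in that disc.

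Add a generic strand $d$. Let $W_s$ consist of $\infty$ and the times at which $d$ meets $s,x_1,y_1$. Define $W_t$ in the same way from $t,x_3,y_3$. In the coordinate $d(z)$ we have $W_s=(\xi,\infty,1,B)$, and in the coordinate $(z-d(z))/\theta$ we have $W_t=(0,\infty,1,B)$.

Let $W\subset\PP^1$ be a finite set of times, preserved by a M\"obius involution $\iota$ that fixes a point $o\in W$. Choose a coordinate $\zeta$ on $\PP^1$ with its pole at $o$, and put $l(z)=z-o$, or $l=1$ if $o=\infty$. A \emph{lock} on $W$ consists of the strands
\[
\zeta(h)\,l(z)\quad(h\in W\setminus\{o\}),\qquad \zeta(z)\,l(z),\qquad \zeta(\iota z)\,l(z),
\]
all multiplied by a common generic constant and translated by a common generic strand. The strands of the first kind form a pencil, concurrent at time $o$. The last two meet the member indexed by $h$ at the times $h$ and $\iota h$, and meet each other at the second fixed point of $\iota$.

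To \emph{extract a root} of an ordered quadruple of times, write it as $(0,\infty,1,\lambda)$ in a suitable coordinate and choose $\rho$ with $\rho^2=\lambda$. Then add a lock on $\{0,\infty,1,\rho,\rho^2\}$, with $\iota(z)=\rho^2/z$ and $o=\rho$. We use one of the following two systems of locks.

\begin{itemize}
\item[(A)] Let $B=4$. Extract the root $\rho=-2$ of both $W_s$ and $W_t$. On the side of $W_t$, add a lock on $\{-2,1,4,\infty\}$ with $\iota(z)=2-z$ and $o=1$. On the side of $W_s$, extract a root $\nu$ of the quadruple $(\rho^2,\infty,1,\rho)$. Thus $\nu^2=\rho/(1+\rho)$, which equals $2$ at $\xi=0$.
\item[(B$_n$)] Let $B$ be transcendental, and give both $W_s$ and $W_t$ \emph{depth} $n\geq1$, in the following sense. Depth $0$ requires nothing. To give $(0,\infty,1,\lambda)$ depth $k+1$, extract a root of it and a root of $(1,\infty,0,\lambda)$. For each of these two extractions, give depth $k$ to the quadruples $(0,\infty,1,\rho)$ and $(\rho,\infty,1,\rho^2)$, whose cross-ratios are $\rho$ and $-\rho$.
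\end{itemize}

After the locks, add one more generic strand $d'$. All the strands chosen so far are called \emph{marked}. On each marked strand choose two points, over new times, and add generic strands through them. Do this so that the multiplicities of these \emph{tags} are pairwise distinct, at least $6$, and larger than the multiplicities of all other points on strands. Let $U$ be the final set of strands, and call those not in $U_1$ \emph{outer}.

As $\xi$ moves, we continue the roots analytically and keep the free parameters fixed. We impose two conditions on these parameters.

First, each new strand or lock involves a free summand $L\,(z-z_1)$. We take $z_1\notin D$, and then $L$ large. The new strands then meet the earlier ones near $z_1$ and are far from them over $D$. For $d$, this choice also puts all finite times of the locks near $z_1$, provided $c$ avoids the finitely many poles of these times. So, throughout the motion, \emph{the outer strands meet no strand over $D$, and there they stay outside a disc containing the inner ones.}

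Second, at $\xi=0$, and for each of the finitely many determinations of the roots reached along powers of $c$, each new strand or lock meets the earlier strands at distinct finite times. These times are new and are not times of any lock. This holds for generic parameters. Moreover, two times of the locks on the side of $W_s$ agree at $\xi=0$ only if they agree identically. In case (B$_n$) this follows from the transcendence of $B$. In case (A) these times are $0,\infty,1,4,\pm2,4\pm3\sqrt2$. The times on the side of $W_t$ do not move. After a small perturbation of $c$, \emph{the pattern of meetings outside $D$ is therefore constant during the motion.}

Let $V$ consist of the finite non-nodal times and at least as many further points. We take enough of them for the center of the vertical pencil to be the unique point of largest multiplicity. This defines an arrangement $\cA_0$. Going $j$ times along $c$, and keeping the further points, gives an arrangement $\cA_j$. It has the same inner strands and the same combinatorics. We write $M_j$ for its complement and $\pi^j$ for its group.

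In case (A) we choose all free parameters and the further points rational. The loop $c$ lifts to a closed loop for $\rho$, with winding number $0$ around $0$ and $\pm1$ around $-1$. So it changes the sign of $\nu$, and \emph{$\cA_0$ and $\cA_1$ are real arrangements, conjugate over $\mathbb Q(\sqrt2)$.}

\section{Rigidity}\label{sec-rigid}

In this section $\varphi$ is an automorphism of $\pi^0=K\rtimes Q$.

\begin{prop}\label{prop-rigid}
We have $\varphi(K)=K$. For every clique $C$ of marked strands, $\varphi$ induces an automorphism of $F(C)$. There is a sign $\pm$, independent of $C$, such that this automorphism sends each meridian, and the loop at infinity, to a conjugate of its power $\pm1$.
\end{prop}

\begin{proof}
The map $\varphi^*$ permutes the components of the first resonance variety. A point of multiplicity $k\ge3$ gives a component of dimension $k-1$, and every other component has dimension at most $4$; see \cite{FY,PY}. Hence $\varphi^*$ preserves the component of each tag, and the component $H^1(Q;\C)$ of the vertical pencil. The image of $\varphi(K)$ in $Q$ is thus a finitely generated normal subgroup contained in $[Q,Q]$, so it is trivial. The same applies to $\varphi^{-1}$, and $\varphi(K)=K$.

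The component of a tag restricts onto the coordinate subspace of $H^1(K;\C)=\C^U$ spanned by the strands through it. For the two tags on a marked strand $u$, these subspaces meet in the axis of $u$. So $\varphi^*$ fixes, up to sign, the class dual to the meridian of $u$.

Assume first that $d'\in C$ and $|C|\geq3$. The conjugacy classes in $K$ of the meridians of the strands, and of the loop at infinity, are invariant under $\pi^0$. So are their images under $\varphi$. By Lemma~\ref{lem-pencil}, the action on $F(C)$ includes all pushes of $d'$. The push along a filling loop is pseudo-Anosov~\cite{Kra}, so it fixes no conjugacy class other than the powers of peripheral loops. We know the homology classes of these images in $F(C)$, and they determine the powers. A meridian of a strand outside $C$ goes to $1$, and a meridian of a strand in $C$ goes to a conjugate of itself or of its inverse. The image of the loop at infinity has all its coordinates equal to $\pm1$. It is therefore conjugate to that loop or to its inverse, and all the signs agree with the sign of $d'$.

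For a general clique, add $d$ and $d'$ and then pass to the quotient.
\end{proof}

We call $\varphi$ \emph{positive} if the sign is $+$, and assume this from now on. By the Dehn--Nielsen--Baer theorem, $\varphi$ induces a pure mapping class $\varphi_C$ of $\C\setminus C$. Let $\mu$ be the induced automorphism of $Q$. Conjugation by $\varphi_C$ carries the outer action of $q\in Q$ to that of $\mu(q)$.

The pure mapping class group of a plane with three marked points is the group of pushes of any one of them. Using the coordinates of~\eqref{eq-frames}, we write $\varphi_{\{s,x_j,y_j\}}$ as the push of $s$ along $\sigma_j\in\FF$, and $\varphi_{\{t,x_j,y_j\}}$ as the push of $t$ along $\tau_j\in\FF$. The group $Q$ acts on both $\{t,x_1,y_1\}$ and $\{s,x_2,y_2\}$ through the surjection $g_1$. It acts on both $\{t,x_2,y_2\}$ and $\{s,x_3,y_3\}$ through $g_2$. Since $\FF$ has trivial center,
\begin{equation}\label{eq-match}
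\tau_1=\sigma_2,\qquad \tau_2=\sigma_3 .
\end{equation}
The two remaining elements $\sigma_1$ and $\tau_3$ are controlled by the locks.

\begin{lem}\label{lem-lock}
Let $W$ be $W_s$, $W_t$, or a locked set. Then $\mu$ descends to $\pi_1(\PP^1\setminus W)$ and defines a pure mapping class $\mu_W$. We have $\mu_{W_s}=\sigma_1$ and $\mu_{W_t}=\tau_3$. If $W$ is locked, then $\mu_W$ is represented by a loop of configurations on each of which the permutation $\iota|_W$ is induced by a M\"obius transformation.
\end{lem}

\begin{proof}
In each case there is a clique $E\cup e$, where $E$ is concurrent at one time of $W$ and $e$ meets $E$ at the other times of $W$. In a fiber coordinate in which $E$ is constant, $e$ is a M\"obius isomorphism from $\PP^1\setminus W$ to $\C\setminus E$. The outer action of $Q$ on $F(E\cup e)$ is the push of $e$ along this map, and its kernel is that of $Q\to\pi_1(\PP^1\setminus W)$. So $\mu$ descends, and $\mu_W=e^{-1}\varphi_Ee$.

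In a lock we may use either $e$ or $e\circ\iota$. Hence $\mu_W$ commutes with $\iota$ and preserves its fixed set in Teichm\"uller space. This set is connected, by the uniqueness of Teichm\"uller geodesics. A path in it from the base point to its image gives the required loop.
\end{proof}

Given a free group with basis $a,b$, let $n_x,n_y$ be the exponent sums of $a,b$. Define an integer-valued function $Z$ on it by
\[
Z(a)=Z(b)=0,\qquad Z(gg')=Z(g)+Z(g')+n_x(g)\,n_y(g').
\]
On the commutator subgroup, $Z$ is a homomorphism, independent of the basis up to sign, and $Z([a,b])=\pm1$. The subgroup
\[
\Gamma_k=\{g:\ n_x(g)\equiv n_y(g)\equiv 2Z(g)\equiv0 \bmod 2^k\}
\]
is generated by the $2^k$-th powers and the triple commutators, so it does not depend on the basis either. For $\FF$ we use a basis of meridians of $1$ and $B$.

\begin{prop}\label{prop-div}
If $\sigma_1^{-1}\tau_3\in[\FF,\FF]$, then $Z(\sigma_1^{-1}\tau_3)$ is even in case \textup{(A)}, and divisible by $2^{n-1}$ in case \textup{(B$_n$)}.
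\end{prop}

\begin{proof}
We regard a pure mapping class of a quadruple as a loop of cross-ratios in $\C\setminus\{0,1\}$. The classes $\mu_W$ are all induced by $\mu$, so they agree on common quadruples. If a root of a quadruple has been extracted, Lemma~\ref{lem-lock} shows that its class is the loop $\rho^2$, for some loop $\rho$ in $\C\setminus\{0,\pm1\}$. Write $k_p(\rho)$ for the winding number around $p$.

Choose meridians $a,b$ of $0,1$ such that $b$ lifts to a meridian of $1$. Squaring identifies $\pi_1(\C\setminus\{0,\pm1\})$ with the subgroup freely generated by $a^2$, $b$ and $aba^{-1}$. Now $Z$ is the signed sum, over the letters $b^{\pm1}$ of a word, of the exponent sum of $a$ before that letter. For the induced bases this gives
\begin{equation}\label{eq-square}
Z(\rho^2)=2Z(\rho)+2Z(-\rho)+k_{-1}(\rho),
\end{equation}
where $\rho^2$, $\rho$ and $-\rho$ are read as loops in $\C\setminus\{0,1\}$.

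In case (A), let $\rho_s,\rho_t$ be the loops over $\sigma_1,\tau_3$. A quadruple with the symmetry of $\{-2,1,4,\infty\}$ is harmonic and cannot move. So $-\rho_t$ is trivial in $\C\setminus\{0,1\}$, and $k_0(\rho_t)=k_{-1}(\rho_t)=0$. The extraction of $\nu$ shows that $k_0(\rho_s)-k_{-1}(\rho_s)$ is even. The hypothesis gives $k_0(\rho_s)=k_0(\rho_t)$. Thus $k_{-1}$ is even on $\rho_s^{-1}\rho_t$, and \eqref{eq-square} applies.

In case (B$_n$), we claim that the class of a quadruple of depth $k$ lies in $\Gamma_k$. This is trivial for $k=0$. At depth $k+1$ we have $\rho,-\rho\in\Gamma_k$ by induction, so $2^k$ divides $k_0(\rho)$ and $k_{-1}(\rho)$. Hence $2^{k+1}$ divides the winding number of $\rho^2$ around $0$, and $2^k$ divides $Z(\rho^2)$ by~\eqref{eq-square}. The second extraction treats the winding number around $1$. This proves the claim, and so $\sigma_1^{-1}\tau_3\in\Gamma_n$.
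\end{proof}

\section{Fundamental groups}\label{sec-groups}

The motion of $s$ destroys the coincidences among the inner strands. We show that its braid $\beta$ nevertheless normalizes their monodromy.

\subsection{The eight strands}

\begin{lem}\label{lem-trans}
In $U_0$, every arc joining a cross pair is a vanishing arc.
\end{lem}

\begin{proof}
We must show that $G(U_0)$ is transitive on the arcs joining a given cross pair $\{u,v\}$. One of $x_2,y_2$ is not in the pair. We assume that it is $x_2$; the other case is the same with left and right exchanged.

Apply the proof of Lemma~\ref{lem-steep} to $x_2$ and the six strands outside the second block. Take the base time real, at the left end of the window. In the fiber, the six points lie in a disc $\Omega$, the point $x_2$ lies to the left of $\Omega$, and $y_2$ stays much further to the left throughout the window. The group of pushes of $x_2$ is $F'*\langle y\rangle$, where $F'$ comes from $\Omega$ and $y$ is the twist around the segment $x_2y_2$. Let $F_1\subset F'$ be the normal closure in $F'$ of the meridians of the first and third blocks.

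The window shows that $G(U_0)$ contains $F_1$, and that for each $\gamma\in F'$ it contains an element $\gamma\kappa$, with $\kappa$ a pure braid supported in $\Omega$. Now let the time go to the left, once around a large circle, and back. For large $m$, the points $x_2,y_2$ stay outside a disc containing the other six. As $x_2$ and $y_2$ are parallel, the monodromy is the central full twist times an element $\gamma\kappa$ of the same form, with $\gamma=y^{-1}$.

Consider the pushes $p$ with $pF_1p^{-1}\subset G(U_0)$. This set contains $1$ and is stable under the maps $p\mapsto\gamma\,\kappa p\kappa^{-1}$ and their inverses. Each $\kappa$ preserves $F'$ and $F_1$ and fixes $y$. Induction on the number of letters $y^{\pm1}$ shows that the set contains every push. By Lemma~\ref{lem-arcs}(1), with $C=\{s,t,y_2\}$, it now suffices to prove transitivity after forgetting $x_2$.

Lemma~\ref{lem-steep} provides all pushes of $y_2$ that have linking number zero with $s$ and $t$. Suppose that $v=y_2$. Any two arcs from $u$ to $y_2$ differ by a push of $y_2$, so it suffices to shift $(n_s,n_t)$ arbitrarily. By~\eqref{eq-wind}, the shift is $(\omega_B-\ell_{us},\ \omega_{\theta B}-\ell_{ut})$. The table shows that this maps onto $\Z^2$ for each of $u=x_1,y_1,x_3,y_3$.

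If $y_2$ is not in the pair, we forget it too, by Lemma~\ref{lem-arcs}(2). The six remaining strands are obtained from $u,v$ by adding strands parallel to one of them. Lemmas~\ref{lem-pencil} and~\ref{lem-arcs}(1) reduce the claim to the two strands $u,v$, for which there is only one arc.
\end{proof}

\begin{prop}\label{prop-core}
In $P(U_0)$ we have $[\beta,G(U_0)]\subset R(U_0)$. In particular, $\beta$ normalizes $G(U_0)$ and $R(U_0)$.
\end{prop}

\begin{proof}
The kernel of $P(U_0)\to\prod_jP(\{s,t,x_j,y_j\})$ is generated by twists around arcs joining cross pairs. To see this, start from $s,t$ and add the other strands one at a time. At each step, the pushes in the kernel are generated by conjugates of meridians of the other blocks. These are twists of the stated kind, and the earlier twists lift. By Lemma~\ref{lem-trans}, the kernel lies in $R(U_0)$, so we may work in the product.

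The images of $\beta$ and $G(U_0)$ lie in $\BB^3$, where $\BB$ is the fundamental group of the space of pairs $(s,t)$ of distinct points of $S$. Let $F_s,F_t\subset\BB$ be the normal subgroups of pushes, and let $\BB_s,\BB_t$ be their intersections with $\ker\ell_{st}$. Then $\BB_s$ is normally generated by the meridians of $s=1$ and $s=B$, similarly for $\BB_t$, and $\BB_s\BB_t=\ker\ell_{st}$. Let $T$ be a meridian of $s=t$. Its normal closure, in $\BB$ or in $F_t$, is $N=F_s\cap F_t$. Put
\[
N_0=[N,\BB]=N\cap\ker\ell_{st},\qquad N_1=[N_0,\BB].
\]
We need the following identities:
\begin{equation}\label{eq-comm}
[N,\BB_s]=[N,\BB_t]=N_0,\qquad [N_0,\BB_s\BB_t]=[N_0,F_t]=N_1 .
\end{equation}

The centralizer of $T$ contains $T$ and the motions of $s,t$ as a close pair. So it surjects onto $\BB/\BB_s$ and onto $\BB/\BB_t$. Thus $T$ is central modulo $[N,\BB_s]$ and modulo $[N,\BB_t]$, which gives the first two identities.

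Complete $T$ to a standard basis $T,a,b$ of $F_t$. Then $N_0$ is normally generated by $[T,a]$ and $[T,b]$. Each of these commutes with a full twist on three points, and this twist has $\ell_{st}=1$. So they are central modulo $[N_0,\BB_s\BB_t]$. Modulo $[N_0,F_t]$, the map $g\mapsto[T,g]$ is a homomorphism from $F_t$ to an abelian group. As $\BB$ acts trivially on $H_1(F_t)$, its values commute with the centralizer of $T$, and hence with $\BB$. This proves~\eqref{eq-comm}.

By~\eqref{eq-frames}, the monodromy group maps onto $F_t$ in the first factor. It maps onto $\BB$ in the second, by Zariski's theorem, because $(z,z/\theta)$ is a generic line for the arrangement defining $\BB$. Let $\bar G$ and $\bar R$ be the images of $G(U_0)$ and $R(U_0)$ in $\BB^3$. Let $G_1\subset\bar G$ be the normal closure of the meridians of the times $1,B$, and let $G_2$ be that for the times $\theta,\theta B$. The projections to the three factors are
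\[
\bar R:\ N,\ N,\ N;\qquad G_1:\ \BB_t,\ \BB_s,\ 1;\qquad G_2:\ 1,\ \BB_t,\ \BB_s .
\]
The subgroups $[[\bar R,G_1],G_2]$ and $[[\bar R,G_2],G_1]$ of $\bar R$ lie in the second factor. By~\eqref{eq-comm} they generate $1\times N_1\times1$. The subgroup $[[\bar R,G_1],\bar G]$ lies in $N_1\times N_1\times1$ and projects onto $[N_0,F_t]=N_1$ in the first factor. Hence $\bar R\supset N_1\times1\times1$.

Finally, $\beta\in[F_s,F_s]\times1\times1$. We have $[F_s,F_t]\subset N_0$, which is central modulo $N_1$. So the commutator map $F_s\times F_t\to N_0/N_1$ is multiplicative in each variable, and it vanishes on $[F_s,F_s]$. Thus $[\beta,\bar G]\subset N_1\times1\times1\subset\bar R$.
\end{proof}

\subsection{The other strands}

\begin{prop}\label{prop-inner}
The braid $\beta$ normalizes $G(U_1)$ and $R(U_1)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem-pencil} and~\ref{lem-steep}, $G(U_1)$ is the intersection of the preimage of $G(U_0)$ with a normal subgroup of $P(U_1)$. So $\beta$ normalizes it.

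Let $\gamma,\gamma'$ be arcs for $U_1$ joining the same nodal pair. Suppose that some $g\in G(U_0)$ carries one to the other after forgetting $U_1\setminus U_0$. We claim that they are in the same $G(U_1)$-orbit. Extend $g$ one strand at a time, each time correcting it by a push according to Lemma~\ref{lem-arcs}. This can only fail at the third strand of a bridge for the given pair. In particular, it never fails for $\{s,t\}$.

For a cross pair, the correction at its $i$-th bridge is possible if $\delta_i(g)$ equals the difference between the values of $n_{e_1}+n_{e_2}+n_{e_3}$ on $\gamma'$ and on $\gamma$. When we extend $g$ to $b_1$ and $b_2$, we are free to push these points around $s$ and $t$ along loops missing the arc. So we may prescribe $\omega_{p_1},\omega_{p_1'},\omega_{p_2},\omega_{p_2'}$, and hence $\delta_1(g),\dots,\delta_4(g)$. This proves the claim.

By the claim and Lemma~\ref{lem-trans}, all arcs joining cross pairs are vanishing arcs for $U_1$, and $\beta$ permutes them. Embed $P(U_0)$ in $P(U_1)$ by means of a disc containing only the points of $U_0$. The claim shows that this embedding takes $R(U_0)$ into $R(U_1)$. Forget $U_1\setminus U_0$ from the arc $\beta^{\pm1}\alpha$ and draw the result in the disc. Its twist lies in $R(U_0)$ by Proposition~\ref{prop-core}. By the claim, this arc is in the $G(U_1)$-orbit of $\beta^{\pm1}\alpha$. So the twist around $\beta^{\pm1}\alpha$ lies in $R(U_1)$. Since $\beta$ normalizes $G(U_1)$, the proposition follows.
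\end{proof}

\begin{prop}\label{prop-iso}
There is an isomorphism $\Phi_j\colon\pi^0\to\pi^j$ that respects the semidirect decompositions and the linking numbers of non-nodal pairs. On $K$ it is induced by a homeomorphism of the fiber that acts as $\beta^j$ on the disc containing the inner strands.
\end{prop}

\begin{proof}
The monodromy group is generated by two subgroups. Loops in $D$ give $G(U_1)$, acting in the disc of the inner strands. Loops outside $D$ give the other one. The motion along $c^j$ defines a compactly supported homeomorphism of the base fiber, which acts as $\beta^j$ on that disc. The pattern of meetings outside $D$ is constant, so this homeomorphism conjugates the second subgroup for $\cA_0$ to the second subgroup for $\cA_j$. By Proposition~\ref{prop-inner}, it preserves $G(U_1)$ and $R(U_1)$. Hence it identifies the groups $G$, $R$ and $K$ of the two arrangements.

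We are left with two surjections from free groups of the same rank onto $G/R$. Each sends at least half of a basis to $1$, because of the further points of $V$. For any two generating tuples $\mathbf g,\mathbf g'$ of the same length, Nielsen moves give
\[
(\mathbf g,\mathbf 1)\sim(\mathbf g,\mathbf g')\sim(\mathbf 1,\mathbf g').
\]
So the two surjections differ by an isomorphism of the free groups, and this gives $\Phi_j$. The linking numbers of non-nodal pairs are defined on $G/R$, so they are preserved.
\end{proof}

\section{The determinant test}\label{sec-bias}

\subsection{Functions on arcs}

Let $f=\{u,v\}$ be a nodal pair. A set $E$ of other strands is \emph{adapted} to $f$ if $E\cup u$ and $E\cup v$ are cliques. Map $F(U)$ to the $3\times3$ matrices over $\Z[F(E)]$ by sending a basis of meridians to
\[
u\mapsto 1+E_{12},\qquad v\mapsto1+E_{23},\qquad a\mapsto\operatorname{diag}(1,a,1)\quad(a\in E),
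\]
and all other basis elements to $1$. Then $[gug^{-1},hvh^{-1}]$ goes to the central matrix $1+\bar g^{-1}\bar h\,E_{13}$, where the bar denotes the image in $F(E)$. We identify $\bar g^{-1}\bar h$ with the homotopy class in $\C\setminus E$ of the path from $u$ to $v$ that joins the two meridians.

Every other nodal pair has a strand outside $E\cup\{u,v\}$, so its relators go to $1$. We thus obtain a central extension of $K$ by $\Z[F(E)]$, and hence a homomorphism $H_2(K)\to\Z[F(E)]$. On the torus of two commuting elements, its value is the commutator of their lifts. So it sends the torus of two commuting meridians of $u$ and $v$ to the class of the path joining them, and it kills the tori of the other nodal pairs. These homomorphisms are compatible with passing to subsets of $E$.

A function $\psi$ on paths from $u$ to $v$, with values in an abelian group, is \emph{admissible} if it is written as a sum of functions each of which depends only on the class in $\C\setminus E$ for some adapted $E$. It then defines a homomorphism on $H_2(K)$. This homomorphism has value $\psi(\gamma)$ on the torus of two commuting meridians joined by $\gamma$, and value $0$ on the tori of the other pairs.

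Let $\Lambda=\Z[X,Y]/(X^2,Y^2)$, and define $\chi\colon Q\to\Lambda^\times$ by $\chi=(1+X)^{\eta_1}(1+Y)^{\eta_2}$, where
\[
\eta_1=\delta_1-\delta_2=\omega_1+\omega_{p_1'}-\omega_{p_1},\qquad
\eta_2=\delta_3-\delta_4=-\omega_{\theta B}+\omega_{p_2'}-\omega_{p_2}.
\]

\begin{prop}\label{prop-psi}
For each $\cA_j$ there is a homomorphism $\Psi\colon H_2(K)\to\Lambda^{13}$ with $\Psi(q\,\mathbb T_f)=\chi(q)\,\mathbf e_f$ for all $q\in Q$, where $(\mathbf e_f)$ is the standard basis.
\end{prop}

\begin{proof}
For each $f$ we need an admissible function $\psi_f$ that takes the value $\chi(q)$ on the transport of $\gamma_f$ along $q$.

For a cross pair, the twelve strands of its bridges form an adapted set. Let $m_i$ be the sum $n_{e_1}+n_{e_2}+n_{e_3}$ for the $i$-th bridge, and take $\psi_f=(1+X)^{m_1-m_2}(1+Y)^{m_3-m_4}$.

For $\{s,t\}$, the three blocks are adapted, and a path has three classes $w_1,w_2,w_3\in\FF$ in the coordinates of~\eqref{eq-frames}. We have $n_x(w_j)=n_{x_j}$ and $n_y(w_j)=n_{y_j}$. Put $k_1=n_{x_1}+n_{b_1}$ and $k_2=n_{y_3}+n_{b_2}$, and
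\begin{align*}
\Theta&=Z(w_1)+Z(w_2)+Z(w_3)-n_{x_1}n_{y_1}-n_{x_3}n_{y_3},\\
\psi_{\{s,t\}}&=1+k_1X+k_2Y+(\Theta+n_{x_1}n_{b_2}+n_{b_1}n_{y_3}+n_{b_1}n_{b_2})\,XY .
\end{align*}
This function is admissible. If $w_1w_2w_3\in[\FF,\FF]$, then $\sum_j n_{x_j}=\sum_j n_{y_j}=0$, and expanding $Z$ gives $Z(w_1w_2w_3)=\Theta-n_{x_1}n_{y_3}$. In that case
\begin{equation}\label{eq-psi}
\psi_{\{s,t\}}=(1+X)^{k_1}(1+Y)^{k_2}\bigl(1+Z(w_1w_2w_3)\,XY\bigr).
\end{equation}
By~\eqref{eq-frames}, the transport of $\alpha$ along $q$ has classes $(g_1,\ g_1^{-1}g_2,\ g_2^{-1})$, whose product is $1$. By~\eqref{eq-wind}, it has $k_i=\eta_i(q)$. So the value is $\chi(q)$.
\end{proof}

\subsection{The bias of an isomorphism}

Call an isomorphism $\varphi\colon\pi^i\to\pi^j$ \emph{compatible} if it respects the subgroups $K$ and the characters $\chi$. The tori generate $H_2(K)$ over $\Z Q$. So there is a unique matrix $A(\varphi)$ over $\Lambda$ with $\Psi\circ\varphi_*=A(\varphi)\Psi$; its columns are the vectors $\Psi(\varphi_*\mathbb T_f)$. This matrix is multiplicative in $\varphi$, and hence invertible. We can write uniquely
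\[
\det A(\varphi)=\pm(1+X)^{k}(1+Y)^{k'}\bigl(1+\mathrm b(\varphi)XY\bigr),\qquad k,\,k',\,\mathrm b(\varphi)\in\Z.
\]
The \emph{bias} $\mathrm b(\varphi)$ is additive under composition.

\begin{prop}\label{prop-bias}
\leavevmode
\begin{enumerate}
\item A compatible isomorphism induced by a homotopy equivalence has bias $0$.
\item The isomorphism $\Phi_j$ is compatible, and its bias is $-jZ(c)$, where $Z(c)=\pm1$.
\item A positive automorphism of $\pi^0$ is compatible. Its bias is even in case \textup{(A)}, and divisible by $2^{n-1}$ in case \textup{(B$_n$)}.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The equivalence lifts to the coverings $M_K$. By Proposition~\ref{prop-zvk}, $A(\varphi)$ is the image under $\chi$ of an invertible matrix over $\Z Q$. Its determinant comes from a unit of the Laurent polynomial ring $\Z[H_1(Q)]$, and so it lies in $\pm\chi(Q)$.

(2) Compatibility is part of Proposition~\ref{prop-iso}. The matrix is diagonal, with entries $\psi_f(\beta^j\gamma_f)$. The cross pairs contribute only powers of $1+X$ and $1+Y$. The arc $\beta^j\alpha$ has classes $(c^{-j},1,1)$, and we apply~\eqref{eq-psi}.

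(3) The difference of two linking numbers in a clique of three strands is a homomorphism on its pure mapping class group. It is therefore preserved by $\mu$. Since
\begin{gather*}
\omega_1=\ell_{tx_1}-\ell_{x_1y_1},\qquad \omega_{\theta B}=\ell_{sy_3}-\ell_{x_3y_3},\\
\omega_{p_i'}-\omega_{p_i}=(\ell_{tb_i}-\ell_{b_1b_2})-(\ell_{sb_i}-\ell_{b_1b_2}),
\end{gather*}
the automorphism $\varphi$ is compatible.

Let $E$ be a set of marked strands adapted to $f=\{u,v\}$. Apart from its corner entry, the matrix of an element of $K$ depends only on its images in $F(E\cup u)$ and $F(E\cup v)$. By Proposition~\ref{prop-rigid}, $\varphi$ acts on both groups and preserves the conjugacy classes of meridians. So the map $H_2(K)\to\Z[F(E)]$ kills $\varphi_*\mathbb T_{f'}$ for $f'\ne f$, and it sends $\varphi_*\mathbb T_f$ to a single path class. Hence $A(\varphi)$ is diagonal, and the cross pairs do not contribute to the bias.

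Now let $f=\{s,t\}$ and let $E$ be the $j$-th block. On the two groups, $\varphi$ acts as the pushes $\sigma_j$ and $\tau_j$, followed by inner automorphisms. The two conjugating elements have the same image in $F(E)$, because this group has trivial center. So the path class of $\varphi_*\mathbb T_f$ is $w_j=\sigma_j^{-1}\tau_j$, and \eqref{eq-match} gives
\[
w_1w_2w_3=\sigma_1^{-1}\tau_3 .
\]
The admissible functions $\sum_jn_{x_j}$ and $\sum_jn_{y_j}$ are zero on all vanishing arcs, so they define the zero homomorphism on $H_2(K)$. Evaluating them on $\varphi_*\mathbb T_f$ shows that $w_1w_2w_3\in[\FF,\FF]$. The path classes for the various sets $E$ agree on common subsets, so \eqref{eq-psi} holds for them. Thus $\mathrm b(\varphi)=Z(\sigma_1^{-1}\tau_3)$, and Proposition~\ref{prop-div} concludes the proof.
\end{proof}

We can now prove the two main results.

\begin{thm}\label{thm-pair}
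There are two real line arrangements, Galois-conjugate over $\mathbb Q(\sqrt2)$, whose complements in $\PP^2(\C)$ have isomorphic fundamental groups and are not homotopy equivalent.
\end{thm}

\begin{proof}
Take $\cA_0$ and $\cA_1$ in case (A). Their groups are isomorphic by Proposition~\ref{prop-iso}. Suppose that $h\colon M_0\to M_1$ is a homotopy equivalence, and put $\varphi=\Phi_1^{-1}h_*$. Complex conjugation is a homeomorphism of $M_0$ that acts as $-1$ on $H_1$. Composing with it if necessary, we may assume that $\varphi$ is positive. By parts (2) and (3) of Proposition~\ref{prop-bias}, $h_*=\Phi_1\varphi$ is compatible and has odd bias. This contradicts part (1).
\end{proof}

\begin{thm}\label{thm-many}
For every $N$ there are $N$ line arrangements in $\PP^2(\C)$ with the same combinatorics and isomorphic fundamental groups, whose complements are pairwise not homotopy equivalent.
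\end{thm}

\begin{proof}
Take the arrangements $\cA_j$, $0\le j<2^{n-1}$, in case (B$_n$). Call a homotopy equivalence $h\colon M_i\to M_j$ positive if $\Phi_j^{-1}h_*\Phi_i$ is positive. By Proposition~\ref{prop-bias}, such an equivalence forces $i\equiv j\bmod 2^{n-1}$, that is, $i=j$. Among any three homotopy equivalent complements, two are related by a positive equivalence. So each homotopy type occurs at most twice, and there are at least $2^{n-2}$ of them.
\end{proof}

Since the line at infinity belongs to each $\cA_j$, the spaces $M_j$ are complements of affine plane curves. They have equal Euler characteristics, so they answer Libgober's question in its original form.

\end{document}
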